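\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath,enumerate}
\usepackage[colorlinks,breaklinks]{hyperref}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\supp}{supp}
\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\D{\mathbb{D}}
\newcommand\E{\mathbb{E}}
\newcommand{\mc}[1]{\mathcal #1}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\allowdisplaybreaks

\begin{document}

\title[Zeta functions of geometrically finite rational maps]{A transfer operator approach to zeta functions and prime orbit theorems for geometrically finite rational maps}
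\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Ruelle and Selberg zeta functions formed from the multipliers of a geometrically finite rational map extend meromorphically to the whole plane. Parabolic cycles and critical points in the Julia set are allowed. The proof accelerates the dynamics near the postcritical cycles by means of a smooth cross section and represents the Selberg zeta function by a Fredholm determinant. Further, unless the map is a power, Chebyshev or Latt\`es map, we prove a prime orbit theorem with a power saving. If, in addition, the Julia set does not lie in a circle, the arguments of the multipliers equidistribute with a power saving. This extends the theorems of Oh and Winter from hyperbolic to geometrically finite maps.
\end{abstract}
\maketitle

\section{Introduction}

In Sullivan's dictionary, the multipliers of a rational map correspond to the complex lengths of the closed geodesics on a hyperbolic $3$-manifold. Let $f$ be a rational map of degree at least $2$, let $J$ be its Julia set and $\delta$ the Hausdorff dimension of $J$. We write $\Per$ for the set of primitive repelling cycles and $\lambda_\gamma$ for the multiplier of $\gamma\in\Per$. With the characters
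\[
 \chi_{s,\ell}(z) = |z|^s (z/|z|)^\ell \qquad (s\in\C,\ \ell\in\Z)
\]
of $\C^*$, the Ruelle and Selberg zeta functions of $f$ are
\begin{equation}\label{zetas}
\begin{aligned}
 \zeta(s,\ell) &= \prod_{\gamma\in\Per}\big(1-\chi_{s,\ell}(\lambda_\gamma)^{-1}\big)^{-1},\\
 Z(s,\ell) &= \prod_{\gamma\in\Per}\prod_{j,k\geq 0}\big(1-\chi_{s,\ell}(\lambda_\gamma)^{-1}\lambda_\gamma^{-j}\bar\lambda_\gamma^{-k}\big).
\end{aligned}
\end{equation}
The two basic questions are whether these products extend meromorphically to $\C$, and whether the multipliers obey a prime number theorem with a power saving.

For hyperbolic maps both questions are settled. The continuation follows from Ruelle's theory of expanding maps \cite{Ruelle76, Ruelle90}. The power saving was proved by Naud \cite{Naud} for certain quadratic polynomials with real Cantor Julia sets. Oh and Winter \cite{OW} proved it for all hyperbolic maps other than power maps, together with the equidistribution of $\arg\lambda_\gamma$ when $J$ does not lie in a circle.

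On the other side of the dictionary, much is known also in the presence of cusps. Mayer \cite{Mayer} treated the Selberg zeta function of the modular surface with transfer operators, and Pohl \cite{Pohl} did so for the Hecke triangle surfaces of infinite area; see also \cite{FP}. The idea is to accelerate a non-uniformly expanding system on its parabolic branches. The accelerated operator is nuclear, and its infinite sums are continued by Taylor expansion at the cusp. For counting, holonomies and exponential mixing on geometrically finite manifolds we refer to \cite{MMO, LP, LPS}.

The corresponding rational maps are the \emph{geometrically finite} ones, for which every critical point in $J$ has a finite orbit \cite{McMullen}. They include all parabolic maps, such as $z^2+1/4$, and all postcritically finite maps, such as $z^2+i$. To the best of our knowledge, both questions have been open for this class, already for $z^2+1/4$. The closest earlier results are the following. Pollicott and Urba\'nski \cite{PU} obtained leading asymptotics, without error terms, for parabolic conformal systems. Haydn and Isola \cite{HI}, and Rugh \cite{Rugh} for interval maps, studied parabolic zeta functions in the variable that records the period. Baladi, Jiang and Rugh \cite{BJR} studied determinants for postcritically finite polynomials. Li and Zheng \cite{LZ} proved prime orbit theorems for expanding Thurston maps with H\"older weights, which excludes $\log|f'|$. Li and Rivera-Letelier have announced a prime orbit theorem for topological Collet--Eckmann maps, a class that contains no map with a parabolic cycle.

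We answer both questions for all geometrically finite maps. If an iterate of $f$ maps a point with local degree $k$ to a parabolic point with $p_0$ attracting petals, we call $p=kp_0$ a \emph{petal number} of $f$. There are only finitely many of them.

\begin{thmA}
Let $f$ be geometrically finite and $\ell\in\Z$. The products \eqref{zetas} converge for $\Rea s>\delta$ and extend meromorphically to all of $\C$. Up to the factors of finitely many cycles, $Z(\cdot,\ell)$ is the Fredholm determinant of a meromorphic family of trace class transfer operators. Each pole of $Z(\cdot,\ell)$ is of the form
\[
 s=\frac{p-j}{p+1}\qquad (\text{$p$ a petal number},\ j\in\N_0),
\]
or satisfies $\Rea s\in-\N_0$. The second alternative is needed only if a critical orbit lands on a repelling cycle.
\end{thmA}

For $z^2+1/4$ the possible poles are $s=(1-j)/2$, exactly as for the surfaces in \cite{Pohl}. Our proof follows the strategy of that article and has to overcome two obstacles. First, the pieces of a Markov partition of $J$ touch each other in general. We therefore replace the cross section by a smooth cutoff function (Section~\ref{sec:systems}) and work with Gevrey functions, an idea used for transfer operators by J\'ez\'equel \cite{Jezequel}. Second, the parabolic germs are not M\"obius maps, and they may be entered through critical points. This produces fractional powers and logarithms, so that derivatives of the Riemann zeta function take the place of Hurwitz zeta functions (Section~\ref{sec:domain}). Theorem~A is the combination of Theorems~\ref{continuation} and~\ref{fredholm} with Proposition~\ref{tails}.

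We call $f$ \emph{exceptional} if it is conjugate to $z^{\pm d}$, to a Chebyshev polynomial or its negative, or to a Latt\`es map. Let $\Li(x)=\int_2^x dt/\log t$.

\begin{thmB}
Let $f$ be geometrically finite and not exceptional. Then there is $\varepsilon>0$ such that
\[
 \#\{\gamma\in\Per \mid |\lambda_\gamma|\leq T\} = \Li(T^\delta)+O(T^{\delta-\varepsilon})\qquad (T\to\infty).
\]
If $J$ is not contained in a circle, then, uniformly in the arcs $I\subseteq\R/2\pi\Z$,
\[
 \#\{\gamma\in\Per \mid |\lambda_\gamma|\leq T,\ \arg\lambda_\gamma\in I\} = \frac{|I|}{2\pi}\Li(T^\delta)+O(T^{\delta-\varepsilon}).
\]
\end{thmB}

Both exclusions are necessary. For an exceptional map of degree $d$, all but finitely many $|\lambda_\gamma|$ are powers of $\sqrt d$. If $J$ lies in a circle, all $\lambda_\gamma$ are real.

For Theorem~B we construct, in Section~\ref{sec:markov}, a second cross section whose return map is a full shift on countably many letters. The acceleration shows that the cycles which miss it are negligible. In Section~\ref{sec:strip} we obtain a zero-free strip by a variant of Dolgopyat's method \cite{Dolgopyat}. Near a parabolic point, $J$ can be arbitrarily close to a line, so the cancellation used in \cite{OW} is not available at every place and scale. The analogous difficulty in \cite{LPS} is met by a large deviation estimate. We use instead a Lyapunov weight, in the manner of Harris' theorem for Markov chains \cite{HM}. Section~\ref{sec:outlook} contains some conjectures.

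\section{Preliminaries}\label{sec:prelims}

Throughout, $f$ is geometrically finite and $\D$ is the open unit disc. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. For standard facts on rational maps we refer to \cite{Milnor}.

\subsection{Expansion}
Let $P$ be the closure of the union of the forward orbits of the critical values. If $P$ has only two points, then $f$ is a power map, and we add to $P$ the forward orbit of a third point of the Fatou set. The set $P$ is countable, the set
\[
 Q=P\cap J
\]
is finite and forward invariant, and every cycle in $J$ is repelling or is a parabolic cycle contained in $Q$ (see \cite{McMullen}).

We endow $X=\wh\C\setminus P$ with its hyperbolic metric, write $B(x,\eta)$ for the discs of this metric and $\|\cdot\|$ for the norms of derivatives. The spherical metric is bounded by a multiple of the hyperbolic one. If $x_n\to\omega\in P$, then $B(x_n,\eta)$ shrinks to $\omega$ for each fixed $\eta$.

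An \emph{inverse branch} of order $n\geq1$ is a holomorphic map $\psi$ with $f^n\circ\psi=\mathrm{id}$. On a simply connected domain in $X$, all inverse branches exist and are univalent maps into $X$. If the domain meets $J$, their spherical derivatives tend to $0$ as $n\to\infty$, uniformly in the branch and locally uniformly in the point (Fatou's shrinking lemma).

Since $P$ does not contain $J$, it is not completely invariant. Thus $f\colon f^{-1}(X)\to X$ is a covering defined on a proper subdomain of $X$. By the Schwarz lemma, for each compact $K\subseteq X$ there is $\vartheta_K<1$ such that every inverse branch satisfies
\begin{equation}\label{expansion}
 \|\psi'(x)\|\leq 1,\qquad\text{and}\qquad \|\psi'(x)\|\leq\vartheta_K\quad\text{if $\psi(x)\in K$.}
\end{equation}

\subsection{Dynamics near $Q$}\label{sec:local}
Let $U$ be a union of open round discs $U_\omega$ centered at the points $\omega\in Q$, and let $U'$ be the union of the closed discs $U'_\omega$ of twice the radius. We call $U$ \emph{small} if
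\begin{enumerate}[(a)]
\item the $U'_\omega$ are pairwise disjoint, $f(U'_\omega)$ meets $U'_{\omega'}$ only if $\omega'=f(\omega)$, we have $U'\cap f^{-1}(Q)=Q$, and $f$ is injective on $U'_\omega$ for periodic $\omega$;
\item every infinite backward orbit in $U'$ converges to a cycle in $Q$, and every infinite forward orbit in $U'\cap J$ lands in $Q$.
\end{enumerate}
By Koenigs' theorem and the Leau--Fatou flower theorem, this holds whenever the radii are sufficiently small.

Fix $N$ such that $f^N$ fixes all periodic points $\omega\in Q$, with multiplier $1$ at the parabolic ones. Let $g$ be the local inverse of $f^N$ which fixes $\omega$. If $\omega$ is repelling, we use a local coordinate in which $g$ is linear. If $\omega$ is parabolic, then $g(z)=z+cz^{p_0+1}+\cdots$ with $c\neq0$. There are $p_0$ disjoint petals, and each $g$-orbit which converges nontrivially to $0$ enters one of them. Each petal is the image of a right half plane under a univalent map $\Psi$ with $g(\Psi(w))=\Psi(w+1)$, and
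\begin{equation}\label{fatou}
 \Psi(w)\sim w^{-1/p_0}\sum_{j\geq0}w^{-j/p_0}P_j(\log w)\qquad (w\to\infty,\ |\arg w|\leq\pi/4).
\end{equation}
Here the $P_j$ are polynomials and $P_0$ is a nonzero constant.

We recall the reason for this classical expansion. For $M\geq0$, comparison of coefficients gives $\Phi_M(z)=\sum_{j=-p_0}^Ma_jz^j+b\log z$ such that $E_M=\Phi_M\circ g-\Phi_M-1$ is $O(z^{M+p_0+1})$. The Fatou coordinate is
\[
\Psi^{-1}=\Phi_M+\sum_{n\geq0}E_M\circ g^n=\Phi_M+O(z^{M+1}),
\]
and inversion by successive substitution yields \eqref{fatou}.

\subsection{Conformal measure and rigidity}\label{sec:cited}
We use the following three results.
\begin{enumerate}[(i)]
\item (McMullen \cite{McMullen}.) There is a non-atomic probability measure $\mu$ with support $J$ such that $\mu(f(E))=\int_E|f'|^\delta\,d\mu$ whenever $f$ is injective on the Borel set $E$. Here $|f'|$ is the spherical derivative, and $\delta>0$.
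\item (Bergweiler--Eremenko \cite{BE}, Eremenko--van Strien \cite{EvS}.) If a nonempty relatively open subset of $J$ lies in a smooth curve, then $J$ lies in a circle.
\item (Ritt \cite{Ritt}.) Let $F$ be rational, and let $\Pi$ be a nonconstant periodic meromorphic function on $\C$ with $F(\Pi(z))=\Pi(az+b)$, $|a|>1$. Then $F$ is exceptional.
\end{enumerate}
The exceptional maps are the postcritically finite maps with Euclidean orbifold. Hence $f$ is exceptional if one of its iterates is.

\subsection{Zeta functions}
Since $\chi_{s,\ell}(z)z^j\bar z^k=\chi_{s+j+k,\ell+j-k}(z)$, we have
\[
 \zeta(s,\ell)=\frac{Z(s+1,\ell+1)\,Z(s+1,\ell-1)}{Z(s,\ell)\,Z(s+2,\ell)}.
\]
It therefore suffices to continue $Z$. In the region of absolute convergence,
\begin{equation}\label{logZ}
 -\log Z(s,\ell)=\sum_{n\geq1}\frac1n\sum_{x}\frac{\chi_{s,\ell}(\lambda)^{-1}}{|1-\lambda^{-1}|^2},\qquad \lambda=(f^n)'(x),
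\end{equation}
where $x$ runs through the repelling fixed points of $f^n$.

We call a smooth function $a$ \emph{Gevrey} if, locally, $|\partial_v^na|\leq C^{n+1}n!^2$ for all $n$ and all unit vectors $v$. This class contains the real-analytic functions, is stable under products and under real-analytic changes of variable, and admits partitions of unity.

\section{A smooth cross section and its return branches}\label{sec:systems}

\subsection{The cross section}
Fix a small $U$ and a Gevrey function $\rho\colon\wh\C\to[0,1]$ which vanishes near $Q$ and equals $1$ outside $U$. One may think of $\rho(x)$ as the probability that an orbit is stopped at $x$. The set $K_0=J\cap\supp\rho$ is a compact subset of $X$.

For $c\in K_0$ let $\pi_c\colon\D\to X$ be a universal covering with $\pi_c(0)=c$, and put $\kappa_c(z)=\pi_c(\eta z)$. For small $\eta>0$, all $\kappa_c$ are injective on $6\D$. We select finitely many of these charts $\kappa_i$ such that the sets $\kappa_i(\D)$ cover $K_0$. We also select Gevrey functions $0\leq\rho_i\leq1$ with compact support in $\kappa_i(\D)$ such that
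\[
 \sum_i\rho_i=\rho\quad\text{on $J$.}
\]

We consider triples $(i,j,\psi)$, where $\psi$ is an inverse branch of some order $n$ on $\kappa_i(6\D)$. We set
\[
 \wh\psi=\kappa_j^{-1}\circ\psi\circ\kappa_i,\qquad a_\psi=\Big(\rho_i\prod_{0<l<n}(1-\rho\circ f^l\circ\psi)\Big)\circ\kappa_i .
\]
The weight $a_\psi$ is Gevrey and has compact support in $\D$. The triple is \emph{essential} if there is $x\in\kappa_i(\overline\D)$ with $\psi(x)\in\kappa_j(\overline\D)$ and $f^l(\psi(x))\in\overline U$ for $0<l<n$.

In the charts, the hyperbolic metric is $2\eta(1+O(\eta^2))|dz|$. By \eqref{expansion} we can choose $\eta$ so small that, with a fixed $\vartheta<1$, every essential triple satisfies
\begin{equation}\label{bounds}
 \text{$\wh\psi$ is defined on $2\D$,}\qquad |\wh\psi|\leq 9/2,\qquad |\wh\psi'|\leq\vartheta,
\end{equation}
as well as $f^l\circ\psi\circ\kappa_i(2\overline\D)\subseteq U'$ for $0<l<n$.

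\subsection{The accelerated branches}
An essential branch of large order describes one long passage near a cycle in $Q$. These branches play the role of the powers of the parabolic generator in \cite{Pohl}.

\begin{prop}\label{branches}
There is a set $\mc B$ of triples satisfying \eqref{bounds} which contains all essential triples and is the disjoint union of a finite set and finitely many sequences $(i,j,\psi_m)_{m\geq m_0}$. In each sequence, the weight $a_{\psi_m}$ does not depend on $m$, and one of the following holds:
\begin{enumerate}
\item[{\rm(R)}] $\wh\psi_m(z)=\beta\big(q^m\phi(z)\big)$ with $0<|q|<1$;
\item[{\rm(P)}] $\wh\psi_m(z)=\beta\big(\Psi(m+\phi(z))^{1/k}\big)$ with $\Psi$ as in \eqref{fatou}, where $p=kp_0$ is a petal number.
\end{enumerate}
Here $\beta$ is a univalent germ at $0$ with $|\beta(0)|\leq1$, and $\phi$ is univalent near $2\overline\D$. Type {\rm(R)} occurs only if $Q$ contains a repelling cycle.
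\end{prop}

\begin{proof}
Fix $i,j$ and put $\Delta_i=\kappa_i(2\overline\D)$. For an essential branch $\psi$ of order $n$ let $\alpha_l=f^{n-l}\circ\psi$. For $0<l<n$ we have $\alpha_l(\Delta_i)\subseteq U'_{\omega_l}$ with points $\omega_l\in Q$ satisfying $f(\omega_{l+1})=\omega_l$. If $l<n-|Q|$, then $\omega_l$ is periodic. For these $l$, property (a) shows that $\alpha_l$ is determined by $\alpha_1$.

There are finitely many possibilities for $\alpha_1$. Fix one which occurs for infinitely many essential branches. It determines an infinite sequence $(\alpha_l)$. By (b), this sequence converges to a cycle in $Q$. The convergence is uniform on $\Delta_i$ because the hyperbolic diameters of the sets $\alpha_l(\Delta_i)$ are bounded.

Choose $l_0$ so large that $\rho$ vanishes on $\alpha_l(\Delta_i)$ for $l\geq l_0$, and that $\alpha=\alpha_{l_0}$ maps $\Delta_i$ into the domain of the linearizing coordinate, or into a single petal, at $\omega=\omega_{l_0}$. In the parabolic case this is possible since $\Delta_i$ is compact and connected and its images avoid $\omega$. Then $\alpha_{l_0+mN}=g^m\circ\alpha$.

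Let $\psi$ be an essential branch of large order $n$ which begins with $\alpha_1$. Write $n=l_0+mN+e$ with $|Q|<e\leq|Q|+N$. Then $f^e\circ\psi=g^m\circ\alpha$, so $\psi(\Delta_i)$ is close to a point $y\in f^{-e}(\omega)$. Let $k$ be the local degree of $f^e$ at $y$. There is a univalent germ $\beta_0$ with $\beta_0(0)=y$ and $f^e(\beta_0(z))=z^k$ in the coordinate at $\omega$. Hence
\[
 \psi=\beta_0\circ(g^m\circ\alpha)^{1/k}
\]
for one of the $k$ roots. In the repelling case we fix $q$ with $q^k=g'(0)$ and let $\phi$ be one of the $k$-th roots of $\alpha\circ\kappa_i$. In the parabolic case we set $\phi=\Psi^{-1}\circ\alpha\circ\kappa_i$ and choose one of the $k$-th roots of $\Psi$. The data $\alpha_1,e,y$ and the root thus label finitely many disjoint sequences, which contain all but finitely many essential triples.

We retain the sequences with infinitely many essential members. For these, $y\in\kappa_j(\overline\D)$ and $f^l(y)\in\overline U$ for $0<l\leq e$. The first fact allows us to set $\beta=\kappa_j^{-1}\circ\beta_0$ and gives \eqref{bounds} for large $m$. The second fact and (a) give $f^l(y)\in Q$ for $0<l\leq e$. Therefore, for large $m$,
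\[
 a_{\psi_m}=\Big(\rho_i\prod_{0<l<l_0}(1-\rho\circ\alpha_l)\Big)\circ\kappa_i .
\]
We take $m_0$ large and put the remaining essential triples into the finite set.
\end{proof}

In case (P), the function $\beta\circ\Psi^{1/k}-\beta(0)$ has an expansion of the form \eqref{fatou} with $p$ in place of $p_0$. By Cauchy's estimates it may be differentiated termwise in a smaller sector. Substituting $w=m+\phi(z)$, we obtain in $H^\infty(2\D)^2$ an asymptotic expansion
\begin{equation}\label{pairs}
 \big(\wh\psi_m,\ m^{1+1/p}\wh\psi_m'\big)\sim\big(\beta(0),c\phi'\big)+\sum_{j\geq1}m^{-j/p}Q_j(\log m),
\end{equation}
where $c\neq0$ and the $Q_j$ are polynomials with coefficients in $H^\infty(2\D)^2$.

\begin{lemma}\label{summable}
There is $\sigma_1\in(0,\delta)$ such that $\sum_{\mc B}\sup_{2\D}|\wh\psi'|^{\sigma_1}<\infty$.
\end{lemma}

\begin{proof}
For a sequence of type (R), any positive exponent works. For type (P), let $W$ be a disc about $0$ such that $\phi(W)$ has diameter less than $1$. The sets $\psi_m(\kappa_i(W))$ are pairwise disjoint. By \eqref{pairs} and $\kappa_i(0)\in J$, their $\mu$-measure is $\asymp m^{-\delta(1+1/p)}$. Hence $\delta(1+1/p)>1$, and this inequality persists for slightly smaller exponents.
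\end{proof}

\section{Function space, trace class property, and meromorphic continuation}\label{sec:domain}

We identify $\C$ with $\R^2$ and write $\langle k,z\rangle=\Rea(\bar kz)$. Let $\mc H$ be the Hilbert space of $2\pi\Z^2$-periodic functions with orthonormal basis
\[
 z\mapsto \exp\big(-|k|^{1/3}+i\langle k,z\rangle\big),\qquad k\in\Z^2.
\]
Its elements are smooth. A function supported in $\D$ is identified with its periodization. Let $\mc O$ be the open set of pairs $(\psi,h)\in H^\infty(2\D)^2$ with
\[
 \sup|\psi|<5,\qquad \sup_{|z|\leq3/2}|\psi'(z)|<1,\qquad \inf|h|>0 .
\]
For $\ell\in\Z$ and a Gevrey function $a$ with compact support in $\D$ we set
\[
 T_s^a(\psi,h)u=a\cdot\chi_{s,\ell}(h)\cdot u\circ\psi .
\]

\begin{lemma}\label{traceclass}
The operator $T^a_s(\psi,h)$ is of trace class on $\mc H$. In the trace norm, it is a $C^\infty$ function of $(s,\psi,h)\in\C\times\mc O$ and is holomorphic in $s$.
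\end{lemma}

\begin{proof}
Put $b=a\chi_{s,\ell}(h)$. Locally uniformly in the parameters, we have $|\partial_v^nb|\leq C^{n+1}n!^2$, and $|\psi'|\leq\vartheta_1<1$ for $|z|\leq 3/2$. Fix $\vartheta_2\in(\vartheta_1,1)$. The matrix entries of the operator are
\[
 e^{|k'|^{1/3}-|k|^{1/3}}I(k',k),\qquad I(k',k)=\frac1{4\pi^2}\int b(z)e^{i\langle k,\psi(z)\rangle}e^{-i\langle k',z\rangle}\,dz ,
\]
where $dz$ is the area measure. Since $I$ is bounded, the entries with $|k'|\leq\vartheta_2|k|$ are $O(\exp(-c|k|^{1/3}))$.

Let $|k'|>\vartheta_2|k|$, with $|k'|$ large. Put
\[
v=k'/|k'|,\qquad n=\big\lfloor(|k'|/2C)^{1/2}\big\rfloor,\qquad \epsilon=n/|k'|.
\]
For $z\in\D$, the function $t\mapsto\langle k,\psi(z+tv)\rangle$ extends holomorphically to $|t|\leq\epsilon$, with derivative bounded by $\vartheta_1|k|$. Cauchy's estimate gives
\[
 \big|\partial_v^je^{i\langle k,\psi\rangle}\big|\leq j!\,\epsilon^{-j}e^{n\vartheta_1/\vartheta_2}.
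\]
We integrate by parts $n$ times in the direction $v$. By the Leibniz rule and $C\epsilon n\leq1/2$,
\[
 |I(k',k)|\leq C\,\frac{n!}{(\epsilon|k'|)^n}\,e^{n\vartheta_1/\vartheta_2}\sum_{l=0}^n(C\epsilon)^l\,l!\leq 2C\,\frac{n!}{n^n}\,e^{n\vartheta_1/\vartheta_2}.
\]
By Stirling's formula this is $O(\exp(-c|k'|^{1/2}))$.

Thus the matrix is absolutely summable, even after multiplication by any power of $1+|k|$. In particular, the operator is of trace class. A derivative of order $M$ in the parameters multiplies the integrand by $(1+|k|)^M$ times a real-analytic function with locally uniform bounds. The same estimates apply to it, and the remaining claims follow.
\end{proof}

\begin{lemma}\label{trace}
Let $b$ be smooth with compact support in $\D$, and let $\psi$ be holomorphic near $\supp b$ with $|\psi|<5$ and $|\psi'|<1$. If $u\mapsto b\cdot u\circ\psi$ is of trace class on $\mc H$, then its trace is
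\[
 \sum_{\psi(z)=z}\frac{b(z)}{|1-\psi'(z)|^2}.
\]
\end{lemma}

\begin{proof}
The trace is $(2\pi)^{-2}\sum_k\int b(z)e^{-i\langle k,z-\psi(z)\rangle}dz$. The map $z\mapsto z-\psi(z)$ is a local diffeomorphism with Jacobian $|1-\psi'|^2$. After a partition of unity we can change variables and apply Poisson summation. Since $|z-\psi(z)|<6<2\pi$, only the lattice point $0$ contributes.
\end{proof}

The transfer operator of the cross section acts on vectors $u=(u_i)$ with entries in $\mc H$ by
\begin{equation}\label{defL}
 (\mc L_{s,\ell}u)_i=\sum_{(i,j,\psi)\in\mc B}T^{a_\psi}_s(\wh\psi,\wh\psi')\,u_j .
\end{equation}

\begin{thm}\label{continuation}
For $\Rea s>1$ the series \eqref{defL} converges absolutely in the trace norm. The map $s\mapsto\mc L_{s,\ell}$ extends meromorphically to $\C$, with principal parts of finite rank and with poles only at the points listed in Theorem~A. The function $\det(1-\mc L_{s,\ell})$ is meromorphic on $\C$ and has no other poles.
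\end{thm}

\begin{proof}
It suffices to consider the sum over one sequence from Proposition~\ref{branches}. Its weight is fixed, and we omit it from the notation. We observe that if $\psi$ is a constant $y$, then each derivative of $T_s$ at $(\psi,h)$ depends on $u$ only through a finite jet of $u$ at $y$.

Consider type (P). We have
\[
 T_s(\wh\psi_m,\wh\psi_m')=m^{-s(1+1/p)}\,T_s(\wh\psi_m,m^{1+1/p}\wh\psi_m').
\]
We insert \eqref{pairs} into the Taylor expansion of $T_s$ at $(\beta(0),c\phi')\in\mc O$. For every $M$ this gives
\[
 T_s(\wh\psi_m,\wh\psi_m')=m^{-s(1+1/p)}\Big(\sum_{j=0}^{M}\sum_l m^{-j/p}(\log m)^lF_{jl}(s)+O(m^{-M/p})\Big)
\]
in the trace norm, locally uniformly in $s$. The sums are finite. The $F_{jl}$ are entire and factor through a jet of fixed order at $\beta(0)$. The sum of the remainders over $m$ is holomorphic for $(p+1)\Rea s+M>p$. The sum of the coefficients of $F_{jl}$ differs by an entire function from
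\[
 (-1)^l\zeta_{\mathrm R}^{(l)}\Big(\frac{(p+1)s+j}{p}\Big),
\]
where $\zeta_{\mathrm R}$ is the Riemann zeta function. Its only pole is $s=(p-j)/(p+1)$.

For type (R), the operator $T_s(\wh\psi_m,\wh\psi'_m)$ is $\chi_{s,\ell}(q)^m$ times the value at $t=q^m$ of the smooth function
\[
 t\mapsto T_s\big(\beta(t\phi),\phi'\beta'(t\phi)\big).
\]
Taylor expansion in $t,\bar t$ at $0$ to order $M$ leaves a remainder which is summable for $\Rea s>-M$. The other terms are finite rank operators, as before, times geometric series with ratios $\chi_{s,\ell}(q)q^j\bar q^{j'}$. Their poles satisfy $\Rea s=-j-j'$.

Finally, near a pole $s_0$ write $\mc L_{s,\ell}=\mc R_s+\sum_{l=1}^L(s-s_0)^{-l}F_l$, with $\mc R_s$ holomorphic and the $F_l$ of finite rank. The function $\det(1-\mc R_s-\sum z_lF_l)$ is a polynomial in $z_1,\ldots,z_L$ whose coefficients are holomorphic in $s$. Hence the determinant is meromorphic at $s_0$.
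\end{proof}

\section{The Selberg zeta function as a Fredholm determinant}

Let $Z_Q(s,\ell)$ be the part of the product $Z(s,\ell)$ which belongs to the finitely many repelling cycles in $Q$. It is entire.

\begin{thm}\label{fredholm}
For sufficiently large $\Rea s$ we have $Z(s,\ell)=Z_Q(s,\ell)\det(1-\mc L_{s,\ell})$.
\end{thm}

\begin{proof}
The trace of $\mc L_{s,\ell}^m$ is a sum over the closed chains
\[
(i_0,i_1,\psi_1),\ (i_1,i_2,\psi_2),\ \ldots,\ (i_{m-1},i_0,\psi_m)
\]
in $\mc B$. The nontrivial translates of $\D$ by $2\pi\Z^2$ do not meet $5\D$. Hence the operator of a chain is of the form treated in Lemma~\ref{trace}, with the map $\wh\psi_m\circ\cdots\circ\wh\psi_1$. By \eqref{expansion} at most one fixed point contributes. It corresponds to a repelling fixed point $x$ of $f^n$, where $n$ is the sum of the orders.

The chain marks a set $S\subseteq\Z/n\Z$ of $m$ times on the orbit of $x$, with $0\in S$, and assigns a chart to each marked time. Conversely, any such marking with nonzero weight comes from a unique chain, since the triples which it defines are essential. We sum over the charts and use $\sum\rho_i=\rho$ on $J$. With $\lambda=(f^n)'(x)$ we obtain
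\[
 \Tr\mc L_{s,\ell}^m=\sum_{n\geq1}\sum_x\frac{\chi_{s,\ell}(\lambda)^{-1}}{|1-\lambda^{-1}|^2}\sum_{\substack{0\in S\subseteq\Z/n\Z\\ |S|=m}}\ \prod_{l\in S}\rho(f^lx)\prod_{l\notin S}\big(1-\rho(f^lx)\big).
\]
The sum of the absolute values is at most $(1-\vartheta)^{-2}(\sum_{\mc B}\sup|\wh\psi'|^{\Rea s})^m$. By Lemma~\ref{summable} this is $O(2^{-m})$ for large $\Rea s$. Then
\[
-\log\det(1-\mc L_{s,\ell})=\sum_{m\geq1}\frac1m\Tr\mc L^m_{s,\ell},
\]
and we may rearrange the terms.

By cyclic symmetry, summation over the pairs $(x,S)$ with $0\in S$ and weight $1/|S|$ is the same as summation over all pairs with $S\neq\emptyset$ and weight $1/n$. The sum over $S\neq\emptyset$ equals
\[
 1-\prod_{l\in\Z/n\Z}\big(1-\rho(f^lx)\big).
\]
This is $0$ if $x\in Q$. Otherwise the cycle of $x$ leaves $U$ by (b), and the value is $1$. Comparison with \eqref{logZ} completes the proof.
\end{proof}

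\section{A Markov cross section}\label{sec:markov}

\subsection{Orbits which avoid an open set}
Let $K\subseteq J\setminus Q$ be compact, and let $\Omega$ be an open set which meets $J$. A \emph{path} from $x\in K$ is a pair $(n,y)$ with $n\geq1$, $y\in K$, $f^n(y)=x$ and $f^l(y)\notin\Omega$ for $0<l<n$. Its \emph{size} is $\|(f^n)'(y)\|$.

\begin{prop}\label{gap}
The orbit of $\mu$-almost every point enters $\Omega$ at a positive time. Moreover, there is $\sigma<\delta$ such that the sum of $(\mathrm{size})^{-\sigma}$ over all paths from $x$ is bounded uniformly in $x\in K$.
\end{prop}

\begin{proof}
After enlarging $K$ we may assume that $K=J\setminus U$ with $U$ small. Let $\Omega'$ be an open disc which meets $J$ and has closure in $\Omega$. Choose $\eta$ so small that the discs $B(x,2\eta)$, $x\in K$, are simply connected, and that every set of hyperbolic diameter at most $2\eta$ which meets $\Omega'$ lies in $\Omega$. By Koebe's theorem, the inverse branches have uniformly bounded distortion on $B(x,\eta)$. Put
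\[
 Y_n=\{z\in J\mid f^l(z)\notin\Omega'\text{ for }0<l<n\},\qquad Y=\bigcap_nY_n .
\]

We first show that $\mu(Y)=0$. The set $Y$ is closed, forward invariant and nowhere dense in $J$. By compactness, for each $\eta'>0$ the numbers $\mu(B(x,\eta')\setminus Y)$, $x\in K$, have a positive lower bound. Let $z\in Y$ not be an iterated preimage of $Q$; this excludes a countable, hence null, set. By (b) we have $f^n(z)\in K$ for infinitely many $n$. Let $\psi$ be the inverse branch which maps $f^n(z)$ to $z$. For a fixed small $\eta'$ there is a round disc $W$ centered at $z$ with
\[
\psi\big(B(f^nz,\eta')\big)\subseteq W\subseteq\psi\big(B(f^nz,\eta)\big).
\]
By conformality, $\mu(W\setminus Y)\geq c\mu(W)$. These discs shrink to $z$ by \eqref{expansion}. The Lebesgue--Besicovitch density theorem gives $\mu(Y)=0$, which proves the first claim.

Let $b_k$ be the supremum over $x\in K$ of the sum of $(\mathrm{size})^{-\delta}$ over the paths from $x$ with size in $[2^k,2^{k+1})$. For such a path, with inverse branch $\psi$, the set $J\cap\psi(B(x,\eta))$ has measure $\asymp2^{-k\delta}$ and lies in $Y_n$. Here $n\to\infty$ uniformly as $k\to\infty$, since the spherical derivative of $f$ is bounded. These sets have bounded overlap. Indeed, if $z$ lies in one of them, then $f^n(z)\in B(x,\eta)$ and $\|(f^n)'(z)\|\asymp2^k$. By \eqref{expansion} this leaves boundedly many values of $n$, and $z$ and $n$ determine $\psi$. Hence $b_k$ is finite and $b_k\to0$.

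Call a path a \emph{first return} if it has no intermediate point in $K$. Each first return comes from an essential triple. By Lemma~\ref{summable}, the sum of $(\mathrm{size})^{-\sigma_1}$ over the first returns from $x$ is bounded.

Given $k_1\geq1$, call a path a \emph{block} if its size is at least $2^{k_1}$ and it consists of a possibly empty path of size less than $2^{k_1}$ followed by a first return. The sum of $(\mathrm{size})^{-\delta}$ over the blocks from $x$ is at most
\[
 C2^{-k_1(\delta-\sigma_1)}+C\sum_{k<k_1}b_k2^{-(k_1-k)(\delta-\sigma_1)} .
\]
We fix $k_1$ such that this is at most $1/2$. The number of paths from $x$ of size less than $2^{k_1}$ is bounded. Hence so is the sum of $(\mathrm{size})^{-\sigma_1}$ over the blocks. By H\"older's inequality there is $\sigma<\delta$ for which the sum of $(\mathrm{size})^{-\sigma}$ over the blocks from any $x$ is at most $3/4$. Every path is a succession of blocks followed by a possibly empty path of size less than $2^{k_1}$. Summing a geometric series completes the proof.
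\end{proof}

\subsection{The cross section and its return map}
Choose a coordinate on $\wh\C$ in which $0$ is a non-periodic point of $J\setminus Q$. If $J$ lies in a circle, let this circle be $\R\cup\{\infty\}$. Returns to a small neighborhood of $0$ take a long time. By the shrinking lemma we can therefore rescale so that $5\D\subseteq X$, and so that each inverse branch $\psi$ on $5\D$ with $\psi(4\D)\cap4\D\neq\emptyset$ satisfies $|\psi'|\leq1/8$.

The next lemma is the construction of nice sets due to Rivera-Letelier \cite{RL}; see also \cite{PRL}. We include its short proof.

\begin{lemma}\label{nice}
There is an open set $V$ with $\D\subseteq V\subseteq2\D$ such that, for each inverse branch $\psi$, the set $\psi(3\D)$ is contained in $V$ or disjoint from $V$.
\end{lemma}

\begin{proof}
Let $W_n=\bigcup_{1\leq k\leq n}f^{-k}(3\D)$ and $W_0=\emptyset$. We show by induction that each component $W$ of $W_n$ which meets $3\D$ has diameter at most $1$. Let $k\geq1$ be minimal such that $f^k(W)$ meets $3\D$. Then $f^k(W)$ is a connected subset of $3\D\cup W_{n-1}$, and so it lies in $4\D$. Hence $W\subseteq\psi(4\D)$ for an inverse branch with $|\psi'|\leq1/8$, which proves the claim. Now let $V$ be the union of $\D$ and the components of $\bigcup_nW_n$ which meet $\D$.
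\end{proof}

Let $\psi_a$, $a\in\mc A$, be the inverse branches $\psi$ such that $\psi(3\D)\subseteq V$ and such that $f^l(\psi(3\D))$ misses $V$ for $0<l<n$, where $n$ is the order. By Lemma~\ref{nice}, the first return map $R$ to $V$ is defined on the disjoint union of the sets $\psi_a(V)$, and it equals $\psi_a^{-1}$ there.

For a word $w=a_1\cdots a_n$ put
\[
 \psi_w=\psi_{a_1}\circ\cdots\circ\psi_{a_n},\qquad r_w=\sup_{3\D}|\psi_w'|,\qquad \mc N_w=\psi_w''/\psi_w' ,
\]
with $r_w=1$ for the empty word. Then $r_w\leq8^{-n}$ and $r_{vw}\leq r_vr_w$. All $\psi_w$ are univalent on $5\D$. By Koebe's theorem, $\mc N_w$ and $\mc N_w'$ are uniformly bounded on $3\D$, we have $|\psi_w'|\asymp r_w$ there, and $r_{vw}\asymp r_vr_w$.

For nonempty $w$, the map $\psi_w$ has a unique fixed point $x_w\in V$. The cycles of $f$ which meet $V$ thus correspond bijectively to the primitive words up to cyclic permutation, and the multiplier is $\psi_w'(x_w)^{-1}$. Let $\Lambda\subseteq J\cap V$ be the set of points on which all iterates of $R$ are defined, and let $[w]=\psi_w(\Lambda)$.

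\begin{prop}\label{tails}
\begin{enumerate}[{\rm(i)}]
\item There is $\sigma_0\in(0,\delta)$ such that
\[
\sum_{a\in\mc A}r_a^{\sigma_0}<\infty\qquad\text{and}\qquad\sum_{\gamma\in\Per,\ \gamma\cap V=\emptyset}|\lambda_\gamma|^{-\sigma_0}<\infty.
\]
\item There is a non-atomic probability measure $\mu_V$ on $\Lambda$, positive on each open set which meets $J\cap V$, such that
\[
 \int u\,d\mu_V=\sum_{a\in\mc A}\int|\psi_a'|^\delta\, u\circ\psi_a\,d\mu_V .
\]
\item We have $\sum_{w\in\mc A^n}r_w^\delta\asymp1$, and $\sum_{\gamma\in\Per}|\lambda_\gamma|^{-\sigma}<\infty$ for $\sigma>\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
For the first sum in (i), apply Proposition~\ref{gap} with $K=J\cap2\overline\D$, $\Omega=V$ and $x=0$.

For the second sum, cover $J\setminus U$ by finitely many small discs $B(c,\eta)$ with $c\in J\setminus U$. A repelling cycle $\gamma\not\subseteq Q$ has a point in one of them. Let $\psi$ be the inverse branch on this disc which follows $\gamma$ once. It determines $\gamma$, and $\|\psi'(c)\|\asymp|\lambda_\gamma|^{-1}$. If $\gamma$ misses $V$, the orbit from $\psi(c)$ to $c$ misses $\frac12\D$. Now apply Proposition~\ref{gap} with $\Omega=\frac12\D$ and with $K$ the closed $\eta$-neighborhood of $J\setminus U$ in $J\setminus Q$.

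For (ii), restrict $\mu$ to $V$, multiply it by the density which converts spherical into Euclidean derivatives, and normalize. The identity holds because almost every point returns to $V$.

By (ii) we have $\mu_V([w])\asymp r_w^\delta$, which gives the first part of (iii). For $\sigma>\delta$ it follows that $\sum_{w\in\mc A^n}r_w^\sigma=O(8^{-n(\sigma-\delta)})$. Together with (i) this gives the second part.
\end{proof}

This completes the proof of Theorem~A.

\section{A zero-free strip and the prime orbit theorem}\label{sec:strip}

From now on $f$ is not exceptional. We call $\ell$ \emph{admissible} if $\ell=0$ or if $J$ does not lie in a circle. For $s=\sigma+it$ we put $\xi=t-i\ell$, so that
\[
 \chi_{s,\ell}(\psi_w')=|\psi_w'|^\sigma e^{i\theta_w},\qquad \theta_w=\Rea(\xi\log\psi_w') .
\]
Further, $\Delta=2\overline\D$.

\subsection{The transfer operator of the return map}
For $\Rea s>\sigma_0$ let
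\[
 \mc M_{s,\ell}u=\sum_{a\in\mc A}\chi_{s,\ell}(\psi_a')\,u\circ\psi_a .
\]
We treat $z$ and $\bar z$ as independent variables and let $\mc M_{s,\ell}$ act on the Hardy space $H^2(3\D\times3\D)$. An element of this space is determined by its values at the points $(z,\bar z)$, $z\in\Delta$, and we regard it as a function on $\Delta$.

Since $\log\psi_a'=\log r_a+O(1)$, the complexified weights are bounded by $r_a^\sigma e^{C(1+|\xi|)}$ for $\sigma_0<\sigma\leq\delta+3$. Since $\psi_a(3\D)\subseteq2\D$, the image of the normalized monomial of bidegree $(j,k)$ has norm at most $e^{C(1+|\xi|)}(2/3)^{j+k}$. Hence $\mc M_{s,\ell}$ is of trace class and holomorphic in $s$. By Hadamard's inequality, the function $Z_V(s,\ell)=\det(1-\mc M_{s,\ell})$ satisfies
\begin{equation}\label{growth}
 \log|Z_V(s,\ell)|\leq\sum_{j,k\geq0}\log\big(1+e^{C(1+|\xi|)}(2/3)^{j+k}\big)=O\big((1+|\xi|)^3\big).
\end{equation}
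By the trace formula for holomorphic contractions \cite{Ruelle76},
\begin{equation}\label{traceM}
 \Tr\mc M_{s,\ell}^n=\sum_{w\in\mc A^n}\frac{\chi_{s,\ell}(\psi_w'(x_w))}{|1-\psi_w'(x_w)|^2}.
\end{equation}
Thus, for $\Rea s>\delta$, the function $Z_V$ is the part of the product $Z$ which belongs to the cycles meeting $V$. In particular, it has no zeros there.

By Proposition~\ref{tails}(iii), the powers of $\mc M_{\delta,0}$ are bounded and $\mc M_{\delta,0}^n1\asymp1$ on $\Delta$. The Ces\`aro means of $\mc M_{\delta,0}^n1$ therefore converge to a function $h$ with $\mc M_{\delta,0}h=h$ and $h>0$ on $\Delta$. We set
\[
 p_w=|\psi_w'|^\delta\,\frac{h\circ\psi_w}{h},\qquad \nu=h\,\mu_V .
\]
Then $\sum_{w\in\mc A^n}p_w=1$, the functions $\log p_w$ are uniformly Lipschitz on $\Delta$, and $\nu$ is an $R$-invariant probability measure. For nonnegative functions $u_1,u_2$ we have
\begin{equation}\label{duality}
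 \int\Big(\sum_{w\in\mc A^n}p_w\,u_1\circ\psi_w\Big)u_2\,d\nu=\int u_1\cdot u_2\circ R^n\,d\nu .
\end{equation}

\subsection{Oscillation of the phases}
The following lemma combines the analogues of the two non-degeneracy properties used in \cite{OW}. The reduction to Ritt's theorem follows an idea of Ji and Xie \cite{JX}.

\begin{lemma}\label{osc}
There are finite sets $\mc A_0\subseteq\mc A$ and $\Lambda_0\subseteq\Lambda$ and constants $c_0,n_0>0$ with the following property. If $n\geq n_0$, $\ell$ is admissible and $r_w\leq c_0$, then there are $w_1,w_2\in\mc A_0^n$ and $x,x'\in\psi_w(\Lambda_0)$ such that $\Theta=\theta_{w_1}-\theta_{w_2}$ satisfies
\[
 |\Theta(x)-\Theta(x')|\geq c_0|\xi|r_w .
\]
\end{lemma}

\begin{proof}
The chain rule gives
\begin{equation}\label{cocycle}
 \mc N_{vw}=\mc N_w+\psi_w'\cdot\mc N_v\circ\psi_w .
\end{equation}
Hence, for each left-infinite word $\mathbf a=\cdots a_2a_1$, the functions $\mc N_{a_n\cdots a_1}$ converge to a holomorphic function $\mc N_{\mathbf a}$ on $3\D$, with error $O(8^{-n})$.

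We claim that there is no point $x\in\Delta$ at which all $\mc N_{\mathbf a}$ agree. Otherwise, by \eqref{cocycle}, they agree at the infinitely many points $\psi_w(x)\in\Delta$, and so they are equal to a single function $\mc N$. Let $L$ solve $L''/L'=\mc N$ on $3\D$. Then \eqref{cocycle} shows that $L\circ\psi_w=A_w\circ L$ with affine contractions $A_w$. The map $L$ is injective, because it is locally injective and $\psi_a^k(3\D)$ shrinks to a point as $k\to\infty$.

As $\mu_V$ has no atoms, there are two distinct letters $a,b$. The branches $\psi_{ab}\neq\psi_{ba}$ have the same order $k$, and $A_{ab}\neq A_{ba}$ have the same linear part. The function $\Pi=L^{-1}$ extends meromorphically to $\C$ by the equation $f^k\circ\Pi=\Pi\circ A_{ab}^{-1}$. By the identity theorem, also $f^k\circ\Pi=\Pi\circ A_{ba}^{-1}$ on $\C$. Thus $\Pi$ is periodic, and $f$ is exceptional by Section~\ref{sec:cited}(iii). This contradiction proves the claim.

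By the claim, \eqref{cocycle} and the compactness of $\Delta$, there are $c>0$, $n_0$ and a finite set $\mc A_0$ as follows. For all $x_0\in\Delta$ and $n\geq n_0$, some $w_1,w_2\in\mc A_0^n$ satisfy $|\mc N_{w_1}(x_0)-\mc N_{w_2}(x_0)|\geq c$. We apply this to $x_0=\psi_w(0)$. For $x,x'\in\psi_w(\Delta)$,
\[
 \Theta(x)-\Theta(x')=\Rea\big(\xi\,(\mc N_{w_1}(x_0)-\mc N_{w_2}(x_0))(x-x')\big)+O(|\xi|r_w^2).
\]
It remains to find $\Lambda_0$ such that the main term has modulus at least $c'|\xi|r_w$ for some $x,x'\in\psi_w(\Lambda_0)$.

If $J\subseteq\R\cup\{\infty\}$, all three factors are real, and any two distinct points of $\Lambda$ will do. Otherwise consider the compact family of univalent maps $F\colon5\D\to\C$ with $F(0)=0$ and $|F'(0)|=1$. The set $\Lambda$ is dense in $J\cap V$. By Section~\ref{sec:cited}(ii), no function $\Rea F$ is constant on $\Lambda$. By compactness, the oscillation of $\Rea F$ on a suitable finite set $\Lambda_0\subseteq\Lambda$ is bounded below uniformly in $F$. We apply this to the rotations of $(\psi_w-\psi_w(0))/\psi_w'(0)$.
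\end{proof}

\subsection{Large frequencies}

\begin{prop}\label{large}
There are $\varepsilon_0,\xi_0>0$ such that $Z_V(s,\ell)\neq0$ whenever $\ell$ is admissible, $|\sigma-\delta|\leq\varepsilon_0$ and $|\xi|\geq\xi_0$.
\end{prop}

\begin{proof}
Suppose that $\mc M_{s,\ell}u=u\neq0$, and put $v=u/h$ on $\Delta$. Let $n\geq n_0$ be a large integer, which will be fixed independently of $s$ and $\ell$. At a point $x\in\Delta$, we write $\E$ for the expectation over $w\in\mc A^n$ with probabilities $p_w(x)$. Then
\[
 v=\E[X_wY_w],\qquad X_w=e^{i\theta_w}v\circ\psi_w,\qquad Y_w=|\psi_w'|^{\sigma-\delta}.
\]
Put $\epsilon=\sup_\Delta(\E|Y_w-1|^2)^{1/2}$. For fixed $n$, Proposition~\ref{tails}(i) and dominated convergence give $\epsilon\to0$ as $\sigma\to\delta$. We assume that $\epsilon\leq1$, $|\sigma-\delta|\leq1$ and $|\xi|\geq1$.

\emph{Step 1: a majorant.} Choose $A\geq1$, independent of $n$, such that
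\[
 |\nabla\log p_w|+|\nabla\log Y_w|+|\nabla\theta_w|\leq A|\xi|/8 .
\]
Define positive functions on $\Delta$ by
\[
 H(x)=\max_{y\in\Delta}e^{-A|\xi||x-y|}\max\Big\{|v(y)|,\frac{|Dv(y)|}{A|\xi|}\Big\},\qquad G=\big(\E[H^2\circ\psi_w]\big)^{1/2}.
\]
The function $\log H$ is $A|\xi|$-Lipschitz. Since $r_w\leq1/8$, the function $\log G$ is $\frac12A|\xi|$-Lipschitz. By the Cauchy--Schwarz inequality,
\[
 |v|\leq(1+\epsilon)G,\qquad |Dv|\leq\tfrac14A|\xi|(1+\epsilon)G\leq\tfrac12A|\xi|G .
\]
It follows that
\begin{equation}\label{HG}
 H\leq(1+\epsilon)G .
\end{equation}

Put $\tau=1/(8A|\xi|)$, and take $\xi_0$ so large that $\tau\leq c_0$. We claim that for $0<c\leq1$ and $x^*\in\Delta$,
\begin{equation}\label{spread}
 |v(x^*)|\leq(1-c)G(x^*)\ \Longrightarrow\ H(x)\leq(1+\epsilon)e^{-c/16}G(x)\quad\text{for $|x-x^*|\leq c\tau$.}
\end{equation}
Indeed, $|v|/G$ is $2A|\xi|$-Lipschitz, so $|v|\leq(1-c/2)G$ within distance $2c\tau$ of $x^*$. In the maximum which defines $H(x)$, the points with $|x-y|\leq c\tau$ thus contribute at most $(1-c/2)G(x)$. The other points contribute at most
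\[
(1+\epsilon)e^{-A|\xi|c\tau/2}G(x)=(1+\epsilon)e^{-c/16}G(x).
\]

\emph{Step 2: cancellation.} We show that if $n$ is large, then for each $M\geq1$ there is $c=c(n,M)>0$ with the following property. If $\epsilon\leq c$ and $\tau/M\leq r_w\leq\tau$, then some $x^*\in\psi_w(\Lambda_0)$ satisfies $|v(x^*)|\leq(1-c)G(x^*)$.

Suppose that there is no such point, and take $w_1,w_2,x,x'$ from Lemma~\ref{osc}. At both $x$ and $x'$ we have $|\E X|\geq(1-2c)G$, and hence
\[
 \E|X-\E X|^2+\E\big[H^2\circ\psi-|X|^2\big]=G^2-|\E X|^2\leq4cG^2 .
\]
All summands on the left are nonnegative, and $p_{w_1},p_{w_2}$ are bounded below in terms of $n$. If $c$ is small in terms of $n$, then at both points and for $j=1,2$,
\[
 X_{w_j}=\big(1+O_n(\sqrt c)\big)\E X,\qquad H\circ\psi_{w_j}\leq2|v\circ\psi_{w_j}| .
\]
The points $\psi_{w_j}(x)$ and $\psi_{w_j}(x')$ have distance at most $4\cdot8^{-n}r_w$, and $|Dv|\leq A|\xi|H$. Therefore
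\[
 v(\psi_{w_j}x')=\big(1+O(8^{-n}|\xi|r_w)\big)\,v(\psi_{w_j}x).
\]
Comparing the values of $X_{w_1}/X_{w_2}$ at $x$ and $x'$, we find
\[
 e^{i(\Theta(x)-\Theta(x'))}=1+O_n(\sqrt c)+O(8^{-n}|\xi|r_w).
\]
On the other hand, $c_0|\xi|r_w\leq|\Theta(x)-\Theta(x')|\leq1$ and $|\xi|r_w\geq1/(8AM)$. This is a contradiction if first $n$ is chosen large and then $c$ small.

Let $E$ be the set on which $H\leq(1+\epsilon)e^{-c/16}G$, and let $\nu_w$ be the normalized restriction of $\nu$ to $[w]$. For $w$ as above, \eqref{spread} shows that $E$ contains $\psi_w(\{z\in\Lambda\mid|z-z_0|\leq c\})$ for some $z_0\in\Lambda_0$. Hence
\begin{equation}\label{proportion}
 \nu_w(E)\geq c_1(n,M)>0\qquad\text{if $\tau/M\leq r_w\leq\tau$.}
\end{equation}

\emph{Step 3: a Lyapunov weight.} Call a word $w$ a \emph{window} if $r_w\leq\tau$ and if $r_{w'}>\tau$ for all proper prefixes $w'$. The cylinders of the windows partition $\Lambda$, and on each of them $H^2$ varies by a factor of at most $e$. Put $\alpha=\delta-\sigma_0$. Let $W\geq1$ be the function on $\Lambda$ with the value
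\[
 W_w=(\tau/r_w)^\alpha
\]
on the cylinder of the window $w$. For any word $w$ with $r_w>\tau$, including the empty word,
\begin{equation}\label{meanW}
 \int_{[w]}W\,d\nu\leq C\sum_{w'}\nu([w'])\Big(\frac{\tau}{r_{w'}}\Big)^\alpha\sum_{a\in\mc A}r_a^{\delta-\alpha}\leq C'\nu([w]).
\end{equation}
Here $w'$ runs through $w$ and its extensions with $r_{w'}>\tau$. The last inequality uses Proposition~\ref{tails}(i) and the fact that, along the prefixes of a given point, the numbers $\tau/r_{w'}<1$ grow at least geometrically.

Let $w$ be a window. Let $\wt w$ be obtained from $w$ by deleting the first $n$ letters, or all letters if there are fewer. By bounded distortion and the invariance of $\nu$, we have $R^n_*\nu_w\asymp\nu_{\wt w}$ with constants independent of $n$. Either $r_{\wt w}>\tau$, or $\wt w$ is a window with $r_{\wt w}\geq8^nr_w$. In both cases $[\wt w]$ is a union of cylinders of windows, and \eqref{meanW} gives
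\begin{equation}\label{drift}
 \int W\,d\nu_{\wt w}\leq C'+8^{-n\alpha}W_w .
\end{equation}
Put $I_w=\int_{[w]}H^2\,d\nu$. It follows that there is $C_2\geq1$ such that, for all large $n$,
\begin{equation}\label{est1}
 \int_{[w]}H^2\cdot W\circ R^n\,d\nu\leq\big(C_2+\tfrac12W_w\big)I_w .
\end{equation}
We now fix $n$ so large that this and Step~2 hold.

Suppose that $W_w\leq4C_2$. By \eqref{drift} and Markov's inequality, at least half of the mass of $\nu_{\wt w}$ lies on windows with $W\leq2(C'+4C_2)$. We use \eqref{proportion} with $M=(2C'+8C_2)^{1/\alpha}$ and obtain a constant $c_2\in(0,1]$ such that
\begin{equation}\label{est2}
 \int_{[w]}H^2\cdot 1_E\circ R^n\,d\nu\geq c_2I_w\qquad\text{if $W_w\leq4C_2$.}
\end{equation}

\emph{Step 4: conclusion.} Put $c_3=1-e^{-c/8}$ and $\kappa=c_2c_3/C_2\leq1$. By \eqref{HG} and the definition of $E$, we have $H^2\leq(1+\epsilon)^2(1-c_31_E)G^2$. We multiply by $1+\kappa W$ and integrate. By \eqref{duality}, \eqref{est1} and \eqref{est2}, with sums over all windows,
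\begin{align*}
 \sum_w(1+\kappa W_w)I_w&\leq(1+\epsilon)^2\int H^2\cdot(1-c_31_E+\kappa W)\circ R^n\,d\nu\\
 &\leq(1+\epsilon)^2\sum_w\big(1+\tfrac34\kappa W_w\big)I_w\\
 &\leq(1+\epsilon)^2(1-\kappa/8)\sum_w(1+\kappa W_w)I_w .
\end{align*}
In the second line, the term $\kappa C_2$ from \eqref{est1} is cancelled by $c_2c_3$ if $W_w\leq4C_2$, and it is at most $\kappa W_w/4$ otherwise. The left hand side is positive, and it is finite by \eqref{meanW}. Since $\kappa$ does not depend on $s$ and $\ell$, we reach a contradiction when $\sigma$ is close enough to $\delta$.
\end{proof}

\subsection{The strip and the counting}

\begin{thm}\label{strip}
There is $\varepsilon_1>0$ such that, for admissible $\ell$, the functions $Z_V(\cdot,\ell)$ have no zeros in $\Rea s\geq\delta-\varepsilon_1$, except for a simple zero of $Z_V(\cdot,0)$ at $\delta$.
\end{thm}

\begin{proof}
By Proposition~\ref{large} and compactness, it suffices to consider $\Rea s=\delta$. Let $\mc M_{\delta+it,\ell}u=u\neq0$, put $v=u/h$, and let $|v|$ attain its maximum on $\Delta$ at $x$. Since
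\[
v=\sum_{w\in\mc A^n}p_we^{i\theta_w}v\circ\psi_w
\]
is a convex combination with positive weights, we have $e^{i\theta_w(x)}v(\psi_wx)=v(x)$ for every word $w$. We apply this to $w^k$ and $w^{k+1}$ and let $k\to\infty$. This gives
\[
 |v(x_w)|=\max_\Delta|v|\qquad\text{and}\qquad e^{i\theta_w(x_w)}=1
\]
for all nonempty $w$. The second identity and \eqref{traceM} imply that
\[
Z_V(\delta+ikt,k\ell)=Z_V(\delta,0)=0\qquad\text{for all $k\in\N$.}
\]
By Proposition~\ref{large}, $t=\ell=0$.

The first identity shows that no eigenfunction of $\mc M_{\delta,0}$ with eigenvalue $1$ vanishes at $x_a$. Hence the eigenspace is spanned by $h$. As the powers of $\mc M_{\delta,0}$ are bounded, the eigenvalue is algebraically simple. Its derivative with respect to $s$ is
\[
 \sum_{a\in\mc A}\int p_a\log|\psi_a'|\,d\nu\leq-\log8 .
\]
Therefore the zero at $\delta$ is simple.
\end{proof}

\begin{proof}[Proof of Theorem~B]
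For admissible $\ell$ and $\Rea s>\delta$ let
\[
 \mc D(s,\ell)=\sum_{\gamma\in\Per}\log|\lambda_\gamma|\;\chi_{s,\ell}(\lambda_\gamma)^{-1}.
\]
By Proposition~\ref{tails}, the difference $\mc D-\partial_sZ_V/Z_V$ is a series which converges absolutely, uniformly in $\ell$, for $\Rea s>\max\{\sigma_0,\delta/2,\delta-1\}$. We decrease $\varepsilon_1$ so that this half plane contains $\Rea s\geq\delta-\varepsilon_1$, and put $\varepsilon_2=\varepsilon_1/2$. By Theorem~\ref{strip}, $\mc D(\cdot,\ell)$ is holomorphic for $\Rea s\geq\delta-\varepsilon_1$, except for a simple pole of $\mc D(\cdot,0)$ at $\delta$ with residue $1$.

We apply the Borel--Carath\'eodory inequality to $\log Z_V$ on the discs with center $\delta+1+it$ and radius $1+\varepsilon_1$, where $\ell\neq0$ or $|t|\geq2$. With \eqref{growth} this gives
\[
 \mc D(s,\ell)=O\big((1+|\xi|)^3\big)\qquad\text{for $\Rea s\geq\delta-\varepsilon_2$,}
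\]
away from the pole.

Let $F$ be a smooth function supported in $\{1/4\leq|z|\leq2\}$. If $J$ lies in a circle, we assume that $F$ is radial. Its Mellin transform
\[
 \wh F(s,\ell)=\frac1{2\pi}\int_0^{2\pi}\!\!\int_0^\infty F(re^{i\theta})\chi_{s,\ell}(re^{i\theta})\,\frac{dr}r\,d\theta
\]
is $O(\|F\|_{C^6}(1+|\xi|)^{-6})$ in vertical strips, and it vanishes if $\ell$ is not admissible. Mellin inversion and a shift of the contour to $\Rea s=\delta-\varepsilon_2$ yield
\begin{align*}
 \sum_\gamma\log|\lambda_\gamma|\,F(\lambda_\gamma/T)&=\sum_\ell\frac1{2\pi i}\int_{\Rea s=\delta+1}\wh F(s,\ell)\mc D(s,\ell)T^s\,ds\\
 &=\wh F(\delta,0)T^\delta+O\big(\|F\|_{C^6}T^{\delta-\varepsilon_2}\big).
\end{align*}

Let $I$ be an arc, which is taken to be all of $\R/2\pi\Z$ if $J$ lies in a circle. We approximate the indicator function of $\{1/2<|z|\leq1,\ \arg z\in I\}$ from above and from below at the scale $T^{-\varepsilon}$, where $\varepsilon=\varepsilon_2/7$. Summation over dyadic ranges gives, uniformly in $I$,
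\[
 \sum_{|\lambda_\gamma|\leq T,\ \arg\lambda_\gamma\in I}\log|\lambda_\gamma|=\frac{|I|}{2\pi}\,\frac{T^\delta}{\delta}+O(T^{\delta-\varepsilon}).
\]
Partial summation completes the proof.
\end{proof}

\section{Some conjectures}\label{sec:outlook}

Theorem~A only gives a list of possible poles. If $f$ has a parabolic cycle and $p$ is its largest petal number, we expect that $Z(\cdot,0)$ typically has an actual pole at $p/(p+1)$. The logarithms in \eqref{fatou} come from the formal invariant of the parabolic germ and have no counterpart for Fuchsian groups. We expect that they are visible in the orders of the later poles.

The proof of Theorem~A relies on the finiteness of $Q$, and we conjecture that $\zeta(\cdot,0)$ has a natural boundary for some maps with an infinite non-recurrent critical orbit in $J$. In contrast, Section~\ref{sec:strip} uses geometric finiteness only through Lemma~\ref{nice} and Proposition~\ref{tails}. We therefore conjecture that Theorem~B holds for all non-exceptional rational maps without recurrent critical points in $J$.

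\end{document}
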